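\documentclass[12pt]{article}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\widehat{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}

\title{Directed Depth-First Search in Almost-Linear Work\\ and Sublinear Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Directed DFS Problem}, we are given a directed graph with $n$ vertices, $m$ arcs and a root, and we must output a tree that some depth-first search from the root would produce. The problem takes linear time sequentially. On sparse graphs, the known parallel algorithms of depth $n^{1-\Omega(1)}$ all do polynomially more work. We give a randomized algorithm with $m^{1+o(1)}$ work and $O(n^{9/10})$ depth for every directed graph. It prepares a family of disjoint paths in parallel, and then aggregates them into a search tree that rarely switches from one to another.
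\end{abstract}

\section{Introduction}

In the \emph{Directed DFS Problem}, the input is a simple digraph $G$ with $n$ vertices and $m$ arcs, and a root $r$ that reaches every vertex. We ask for the tree of a depth-first search (DFS) from $r$, where the search may examine the arcs leaving a vertex in any order. This freedom matters, since the problem is P-complete when the order is prescribed~\cite{Rei85}. A parallel algorithm is measured by its \emph{work}, the total number of operations, and its \emph{depth}, the longest chain of dependent operations. To beat the sequential algorithm on a moderate number of processors, it needs work close to $m$ and depth well below $n$.

Low depth alone has long been achievable. Aggarwal and Anderson~\cite{AA88} gave a randomized algorithm of polylogarithmic depth for undirected graphs, and Aggarwal, Anderson, and Kao~\cite{AAK90} extended it to digraphs. Both reduce the problem to minimum-weight perfect matching, and their work is a large polynomial. The recent deterministic NC algorithm for bipartite matching~\cite{CGG26} addresses randomness rather than work. The parallel minimum-cost flow algorithm of~\cite{BGJV25} has $\widetilde O(\sqrt n)$ depth and $\widetilde O(m+n^{3/2})$ work, which is nearly linear only on dense graphs.

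Low work and sublinear depth have been combined in special cases. Kao and Klein~\cite{KK93} did so for planar digraphs; see~\cite{CDP25} for the parallel complexity of other restricted classes. For undirected graphs, Ghaffari, Grunau, and Qu~\cite{GGQ23} obtained $\widetilde O(m)$ work and $\widetilde O(\sqrt n)$ depth, using dynamic connectivity and the fact that a path can be traversed in either direction. In general digraphs, reachability~\cite{Fin18,JLS19} and breadth-first search~\cite{CF23,RHM23} now take almost-linear work and $n^{1/2+o(1)}$ depth. This leaves the other basic graph search.
\begin{quote}\centering
\textit{Can a DFS tree of a general digraph be computed\\ with almost-linear work and $n^{1-\Omega(1)}$ depth?}
\end{quote}

\paragraph{Our Contributions} We show that it can.

\begin{theorem}\label{thm:main}
There is a randomized parallel algorithm that, with high probability, solves the Directed DFS Problem with $m^{1+o(1)}$ work and $O(n^{9/10})$ depth.
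\end{theorem}

To our knowledge, no such bound was known for any exponent below $1$, even for digraphs of bounded degree. We have not optimized the exponent. Our result does not reach the $n^{1/2+o(1)}$ depth of breadth-first search, and its work overhead is more than polylogarithmic.

\paragraph{Problem Difficulty} A search can traverse a precomputed path in one parallel step. In an undirected graph, it can take the longer side from wherever it meets the path, so each path is used up after $O(\log n)$ meetings. In a digraph, it may always meet the path at its last unvisited vertex and gain nothing.

A second difficulty is getting from one precomputed path to the next. A fresh reachability computation each time costs too much work. The data structures that maintain reachability under deletions in almost-linear total time are sequential, and one deletion can set off a long chain of dependent changes.

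\paragraph{Algorithm Intuition} Our approach resembles the path aggregation method of Chen, Hathcock, Hershkowitz, and Ravi~\cite{CHHR25}. They grow vertex-disjoint paths until they block each other, and they let new paths cut through old ones, so that every route in the final tree switches between the given paths only a few times. In our setting, the number of switches stands for parallel depth.

We first grow many disjoint paths whose removal leaves small strongly connected components. We then aggregate them with a single search, called a \emph{sweep}, which cuts into a path and takes over the rest of it. The sweep may not enter a path in its last few vertices, which we call its \emph{buffer}. Each switch therefore consumes many vertices. The buffers prevent the sweep from being a true DFS, but a few snapshots of its stack and buffers again separate the graph. We close the stacks into cycles, which need no buffers, and use the buffers as the paths of the next round. After a constant number of rounds the buffers disappear.

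To travel between paths, we cross each large component so as to halve it, and we leave small components to a sequential data structure. Random ranks on the arcs let us track in parallel which vertices can still reach a path.

Several ingredients come from earlier work. Reducing DFS to separators made of paths and cycles is due to~\cite{AA88,Kao88,AAK90}, and simultaneous searches appear in~\cite{GPV93,GGQ23}. Least-rank labels are due to Cohen~\cite{Coh97}. Our use of them combines Italiano's treatment of deletions in acyclic graphs~\cite{Ita88} with the principle that a random witness is rarely destroyed~\cite{RZ08}. Balanced two-way search is a standard device in dynamic graph algorithms; see~\cite{HKM12}. The buffered sweep and its analysis are, as far as we know, new.

\section{Preliminaries and Notation}

Paths and cycles are directed and simple, and a single vertex counts as both. \emph{Disjoint} means vertex-disjoint, and \emph{component} means strongly connected component. For a family $\mathcal F$ of paths and cycles, $G-\mathcal F$ is obtained by deleting all their vertices.

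\begin{definition}[Separators]
A family $\mathcal F$ of disjoint paths and cycles is \emph{$s$-separating} if each component of $G-\mathcal F$ has at most $s$ vertices. A \emph{cycle separator} is a single cycle that is $|V(G)|/2$-separating.
\end{definition}

\begin{definition}[Height]
A family $\cC$ of disjoint cycles has \emph{height} at most $h$ in $G$ if it can be divided into layers $\cC_1,\dots,\cC_h$ so that, for every $i$, each component of $G-\cC_1-\dots-\cC_{i-1}$ contains at most one cycle of $\cC_i$.
\end{definition}

We first bound the out-degrees. Let $d=\lceil m/n\rceil+1$. Replace each vertex $v$ by a path whose first vertex receives the arcs entering $v$, and whose vertices each take at most $d-1$ of the arcs leaving $v$. Using as few vertices as possible gives $N\le 2n$ vertices of out-degree at most $d$, and $Nd=O(m)$. Every DFS tree of the new graph contains these paths, and contracting them gives a DFS tree of $G$.

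From now on $N$ and $d$ are fixed, $N$ exceeds a sufficiently large constant, and $G$ denotes an $n$-vertex subgraph of the new graph. The notation $\Oh(\cdot)$ hides factors $N^{o(1)}$, and high probability refers to $N$. We use the following results.
\begin{enumerate}[(T1)]
\item Single-source shortest paths in a digraph with $k$ vertices, $a\ge k-1$ arcs and polynomially bounded nonnegative integer lengths can be computed with $a^{1+o(1)}$ work and $k^{1/2+o(1)}$ depth, with high probability~\cite{CF23,RHM23}. By adding a source and using zero lengths, this also computes \emph{least labels}: if some vertices carry labels, each vertex learns the least label that it reaches, or that reaches it.
\item The components of a digraph and a topological order of them can be found with polylogarithmically many rounds of reachability computations, each of linear total size~\cite{Sch08}. The number of vertices reached by each vertex can be estimated within a factor $1\pm0.1$ by $O(\log N)$ least-label computations~\cite{Coh97}. Both statements hold with high probability.
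\item A deterministic sequential algorithm explicitly maintains the components of a digraph with $a$ arcs under arc deletions in $a^{1+o(1)}$ total time~\cite{BCK24}.
\item Maximal matching~\cite{Lub86} and batches of search tree operations~\cite{PVW83} take nearly linear work and polylogarithmic depth. Dynamic trees support link, cut and find-root in logarithmic sequential time~\cite{ST83}.
\end{enumerate}
A use of (T1) or (T2) is a \emph{call}. On $k$ vertices it costs $\Oh(kd)$ work and $\Oh(\sqrt k)$ depth. By repetition, all calls succeed with high probability, and we analyze the run in which they do.

The first lemma grows the initial paths.

\begin{lemma}\label{lem:grow}
For integers $1\le K\le n$ and $1\le b=\Oh(1)$, an $(n/b)$-separating family of at most $K(b+1)$ paths can be found with $\Oh(nd)$ work and $\Oh(n/K)$ depth.
\end{lemma}
\begin{proof}
Keep $K$ stacks, and call a vertex visited once it has been pushed. In each step, first start the empty stacks at distinct unvisited vertices. Then find a maximal matching between the tops of the stacks and their unvisited out-neighbors. Each matched top pushes its partner. After that, each unmatched top is popped; by maximality, all its out-neighbors are visited. Stop when every vertex is visited. In each step but the last, every stack pushes or pops. So there are at most $2n/K+1$ steps, each of work $\Oh(Kd)$.

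Number the pops in order, breaking ties arbitrarily. Record all stacks at the end, and just before each pop whose number is a multiple of $\lceil n/b\rceil$. Each recorded stack is a root path in the forest formed by the pushes, so their union splits into at most $K(b+1)$ disjoint paths. An arc from a vertex popped before a recorded moment to a vertex not yet popped must end on a stack of that moment. Hence each remaining component is popped between two consecutive recorded moments, or before the first, and has at most $n/b$ vertices.
\end{proof}

The next lemma extends Kao's conversion of a separating path into a cycle~\cite{Kao88} to any threshold.

\begin{lemma}\label{lem:close}
Given an $s$-separating family of $p\ge1$ paths, where $s\le n$, an $s$-separating family of fewer than $pn/s$ cycles can be found with $\Oh(pn/s)$ calls.
\end{lemma}
\begin{proof}
Replace the paths one at a time. Let $P$ be the current path, and let $G'$ be $G$ without the other unprocessed paths and the cycles found so far. We maintain that $P$ is $s$-separating in $G'$. Write $P_{>x}$ for the part of $P$ after $x$, and $P_{\ge x}$ for that part together with $x$.

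While $G'$ has a component with more than $s$ vertices, find by binary search the first $x\in P$ such that $G'-P_{>x}$ has such a component $D$. By this choice, $x\in D$. Let $y$ be the last vertex of $P_{>x}$ with a path to $x$ in $G'$ whose interior avoids $P_{\geq x}$. This path and $P[x,y]$ form a cycle. If there is no such vertex, let $y=x$ and take the cycle $x$. Delete the cycle from $G'$ and replace $P$ by $P_{>y}$. The invariant holds because $P_{\ge x}$ was $s$-separating. When the loop ends, discard $P$.

In the new $G'$, no vertex of $P_{>y}$ reaches a vertex of $D$. Otherwise, take such a path from its last vertex in $P_{>y}$ and continue inside $D$ to $x$. This contradicts the choice of $y$. Every later set $D$ for this path meets $P_{>y}$, so these sets are disjoint and there are fewer than $n/s$ of them.
\end{proof}

In a strongly connected graph, the case $p=1$, $s=n/2$ turns a separating path into a cycle separator. This gives a slow algorithm that we use on small graphs.

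\begin{lemma}\label{lem:slow}
A cycle separator of a strongly connected $G$ can be found with $\Oh(nd)$ work and $\Oh(n)$ depth.
\end{lemma}
\begin{proof}
Run an ordinary DFS, scanning the arcs of the top vertex in parallel at each step. As in Lemma~\ref{lem:grow}, the stack just before pop number $\lceil n/2\rceil$ is $(n/2)$-separating. Apply Lemma~\ref{lem:close}.
\end{proof}

Finally, we give a version of the reduction in~\cite{AAK90} that preserves work.

\begin{lemma}\label{lem:reduction}
A DFS tree can be found in $O(\log^2 N)$ stages. Each stage makes $O(1)$ calls and one cycle separator computation in each of a family of disjoint subgraphs.
\end{lemma}
\begin{proof}
Let $P$ be a path from the root. List the out-neighbors of $P$ that are outside $P$, with those of later vertices of $P$ first. Assign each vertex of $G-P$ to the first listed vertex that reaches it in $G-P$. This is a least-label computation. A DFS that first follows $P$ and then tries the listed vertices in order explores exactly these classes, one at a time. So each class is an independent instance, rooted at its listed vertex.

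Start from an instance with $n_0$ vertices. Call a vertex \emph{heavy} if it reaches more than $3n_0/4$ vertices of its current instance. At most one instance has heavy vertices, and it suffices to eliminate them in $O(\log N)$ stages.

In that instance, let $S$ be the topologically last component whose estimated reach is at least $0.6n_0$. The set $R$ reached by $S$ has more than $n_0/2$ vertices, and no vertex of $R\setminus S$ is heavy. Let $P$ go from the root to $S$, then inside $S$ to a cycle separator $C$ of $S$, and then around $C$. The vertices of $P$ before $S$ are outside $R$. Therefore the listed out-neighbors of $P\cap S$ come first, and together they reach exactly $R\setminus P$ in $G-P$. Each class is thus contained in $R$ or disjoint from it.

Classes disjoint from $R$ have fewer than $n_0/2$ vertices. So any vertex that is still heavy lies in $S-C$, and in that case $S$ was heavy. Hence the largest size of a heavy component at least halves in each stage.
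\end{proof}

\section{Cycle Separator Algorithm}

By Lemma~\ref{lem:reduction}, Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:sep}
A cycle separator of a strongly connected $n$-vertex subgraph can be found with $\Oh(nd)$ work and $\Oh(N^{0.89})$ depth, with high probability.
\end{theorem}

\paragraph{Sweeps} A sweep is given paths $\cQ$ and cycles $\cC$, all disjoint, and an integer $\beta\ge0$. The vertices of $G-\cQ-\cC$ are the \emph{base vertices}. The sweep keeps one stack, initially empty, and a vertex is \emph{visited} once it has been pushed.

The unvisited part of each path of $\cQ$ will always be a prefix. The last $\beta$ vertices of this prefix, or all of them if there are fewer, form the path's \emph{buffer}. The \emph{targets} are the unvisited vertices of $\cQ$ and $\cC$ that lie in no buffer. A \emph{connector} from a non-target $u$ is a path from $u$ to a target whose interior consists of unvisited base vertices. Until the stack is empty and no target remains, the sweep repeats the following operations.
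\begin{itemize}
\item \emph{Pop.} If the top vertex has no connector, pop it.
\item \emph{Switch.} Otherwise choose a connector from the top vertex, push its interior, and let $y$ be its target. If the stack is empty, let $y$ be any target. If $y$ is on a cycle, push the whole cycle, starting at $y$. If $y$ is on a path, push the unvisited part of that path from $y$ onward.
\end{itemize}
The stack is always a path, and the set of targets only shrinks. Each cycle receives one switch, and each switch onto a path consumes at least $\beta+1$ of its vertices. In Section~\ref{sec:sweep} we prove that a sweep with few switches can be computed quickly.

\begin{lemma}\label{lem:sweep}
Suppose that $\cQ\cup\cC$ is $n^{7/9}$-separating, that $\cC$ has $\Oh(n^{2/9})$ cycles and height $\Oh(1)$ in $G-\cQ$, and that $\cQ$ has at most $(\beta+1)n^{1/9}$ vertices in total. Then the sequence of pushes and pops of some sweep can be computed with $\Oh(nd)$ work and $\Oh(n^{8/9})$ depth, with high probability.
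\end{lemma}

\paragraph{Algorithm Overview} Let $b=2^{\lceil\sqrt{\log_2N}\rceil}$. The algorithm keeps two families of paths, $\cQ$ and $\cT$, whose union is $(n/b)$-separating. The family $\cT$ has at most $b$ paths, and the total length of $\cQ$ falls from round to round. Algorithm~\ref{alg:sep} gives the pseudo-code. A round has three parts.
\begin{enumerate}
\item (Line~\ref{l:close}) The few paths of $\cT$ are replaced by cycles.
\item (Lines~\ref{l:while} and~\ref{l:rec}) Further cycles are found recursively, until the remaining components are small enough for Lemma~\ref{lem:sweep}.
\item (Lines~\ref{l:sweep} and~\ref{l:update}) A sweep is run. Its stacks at $b$ chosen moments give the new $\cT$, and its buffers at those moments give the new $\cQ$.
\end{enumerate}

\begin{algorithm}[ht]
\caption{\texttt{Cycle Separator}}\label{alg:sep}
\DontPrintSemicolon
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
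\Input{A strongly connected digraph $G$ with $n$ vertices.}
\Output{A cycle separator of $G$.}
\BlankLine
\lIf{$n\le N^{0.8}$}{\Return the cycle from Lemma~\ref{lem:slow}}
Obtain $\cQ$ from Lemma~\ref{lem:grow} with $K=\lceil n^{0.11}\rceil$, and set $\cT\gets\emptyset$.\;
\For{$t=0,1,\dots,889$}{
  Obtain $\cC$ from $\cT$ by Lemma~\ref{lem:close} in $G-\cQ$, with $s=n/b$.\label{l:close}\;
  \While{$G-\cQ-\cC$ has components with more than $n^{7/9}$ vertices\label{l:while}}{
    Recursively find a cycle separator of each, in parallel, and add these to $\cC$.\label{l:rec}\;
  }
  Run a sweep on $\cQ,\cC$ with $\beta=\lfloor n^{8/9-t/1000}\rfloor$.\label{l:sweep}\;
  If $t<889$, replace $\cQ,\cT$ by the families of Claim~\ref{cl:snap}(\ref{s:many}).\label{l:update}\;
}
Take the path of Claim~\ref{cl:snap}(\ref{s:one}) from the last sweep, in which $\beta=0$.\;
\Return the cycle obtained from it by Lemma~\ref{lem:close} with $s=n/2$.
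\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
We begin with what a sweep produces. Note that $n^{7/9}\le n/b$ when $n>N^{0.8}$.

\begin{claim}\label{cl:snap}
Suppose $\cQ\cup\cC$ is $(n/b)$-separating. From any sweep, one call and $\Oh(n)$ further work of depth $\Oh(1)$ give the following.
\begin{enumerate}
\item\label{s:many} An $(n/b)$-separating family of paths $\cQ'\cup\cT'$ with $|\cT'|\le b$ and $|\cQ'|\le b|\cQ|$, in which each path of $\cQ'$ has at most $\beta$ vertices.
\item\label{s:one} If $\beta=0$, a single $(n/2)$-separating path.
\end{enumerate}
\end{claim}
\begin{proof}
Let $u_1,\dots,u_p$ be the popped vertices, in order. \emph{Moment $i$} is the time just before $u_i$ is popped, and moment $p+1$ is the end of the sweep. Let $S_i$ be the set of vertices on the stack or in a buffer at moment $i$.

Call a base vertex \emph{skipped} if it is never visited. Set $f(u_i)=i$. For a skipped $x$, let $f(x)$ be the least $i$ such that $u_i$ has a path to $x$ whose interior is skipped. Set $f=p+1$ on all vertices for which it is still undefined. One least-label computation finds $f$.

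Consider an arc $(x,y)$ with $f(x)<f(y)$ and $f(x)\le i\le f(y)$. We show that $y\in S_i$. Put $j=f(x)$. Then $u_j$ has a path to $y$ whose interior is skipped, so $y$ is not skipped. Also, $y$ is not popped before moment $i$. If $y\notin S_i$, it is therefore unvisited at moment $i$, and there are two cases.
\begin{enumerate}[I.]
\item If $y$ lies on $\cQ$ or $\cC$, then it is a target at moment $i$, and hence at moment $j$.
\item If $y$ is a base vertex, then it is pushed later as part of a connector. The rest of that connector was already a connector from $y$ at moment $j$.
\end{enumerate}
In both cases $u_j$ had a connector when it was popped, a contradiction.

It follows that each component of $G-S_i$ lies in one of the sets $\{f<i\}$, $\{f=i\}$ and $\{f>i\}$. The set $\{f=i\}\setminus S_i$ contains only base vertices, so its components have at most $n/b$ vertices. For part~\ref{s:one}, take the least $i$ with $|\{f\le i\}|\ge n/2$. There are no buffers, so $S_i$ is the required path.

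For part~\ref{s:many}, let $i_k$ be the least $i$ with $|\{f\le i\}|\ge kn/b$, for $k=1,\dots,b$, and put $i_0=0$. Each set $\{i_{k-1}<f<i_k\}$ has fewer than $n/b$ vertices. So deleting $S_{i_1}\cup\dots\cup S_{i_b}$ leaves components of size at most $n/b$. It remains to split this set into disjoint paths.

The $b$ stacks are root paths in the forest formed by the pushes. Their union $T$ is closed under taking parents, and splits into a family $\cT'$ of at most $b$ disjoint paths. A buffer either stays unchanged to the end, or is pushed whole and in order by one switch. Hence any two buffers are equal or disjoint, and each meets $T$ in a prefix, possibly empty. Let $\cQ'$ consist of the distinct buffers at the chosen moments, with these prefixes removed.
\end{proof}

We now check by induction that, at the start of round $t$, the family $\cQ\cup\cT$ is $(n/b)$-separating and
\[
|\cT|\le b,\qquad |\cQ|\le K(b+1)b^t,\qquad |V(\cQ)|\le n^{1-t/1000}.
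\]
For $t=0$ this is Lemma~\ref{lem:grow}. Claim~\ref{cl:snap} preserves the separation and the first two bounds. Since $t\le 889$ and $0.11+8/9<0.999$, it also gives
\[
|V(\cQ')|\le K(b+1)b^{t+1}\beta\le n^{0.11+o(1)}\,n^{8/9-t/1000}\le n^{1-(t+1)/1000}.
\]

Line~\ref{l:close} produces at most $b^2$ cycles, and none if $\cT$ is empty or $G-\cQ$ has at most $n/b$ vertices. Give each its own layer. Line~\ref{l:rec} is executed at most $\log_2 n$ times per round, and each execution adds one layer of at most $n^{2/9}$ cycles. Thus $\cC$ has $\Oh(n^{2/9})$ cycles and height at most $b^2+\log_2n$. Moreover $|V(\cQ)|\le n^{1-t/1000}\le(\beta+1)n^{1/9}$. So Lemma~\ref{lem:sweep} applies in every round. The last round has $\beta=0$, and the output is a cycle separator.

Apart from recursion, the algorithm uses $\Oh(nd)$ work and $\Oh(n/K+n^{8/9})=\Oh(n^{0.89})$ depth. The base case has depth $\Oh(N^{0.8})$. The recursive instances come in $O(\log N)$ batches, and those in one batch are disjoint and have at most $n/b$ vertices each. There are at most $\sqrt{\log_2N}$ levels of recursion. Recursion therefore multiplies the work and depth by $(O(\log N))^{\sqrt{\log_2N}}=N^{o(1)}$.
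\end{proof}

\section{Sweep Algorithm}\label{sec:sweep}

It remains to prove Lemma~\ref{lem:sweep}. Under its hypotheses there are $\Oh(n^{2/9})$ switches, and at most $n^{1/9}$ of them are onto paths. We divide the sweep into \emph{epochs}, ending an epoch after each switch onto a path. Let $h=\Oh(1)$ be the height of $\cC$ in $G-\cQ$.

A \emph{cell} is a component of the subgraph induced by the currently unvisited base vertices. Cells have at most $n^{7/9}$ vertices. A cell is \emph{small} if it has at most $n^{1/3}$ vertices, and \emph{large} otherwise. An unvisited base vertex is \emph{live} if it has a connector, and \emph{dead} otherwise. All vertices of a cell have the same status. An arc is \emph{open} if its head is live or a target, and \emph{closed} otherwise. Dead vertices stay dead, and closed arcs stay closed.

\paragraph{Algorithm Overview} At the start of each epoch, we use Lemma~\ref{lem:slow} to compute, in parallel, a cycle separator of each large cell that lacks one. Each live small cell has a \emph{pointer}, which is the first open arc leaving it in a fixed order of the arcs. All other ties are also broken by fixed orders.

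A connector starts with an open arc from the top of the stack. Whenever it enters a live cell $W$ at a vertex $e$, it \emph{crosses} $W$ as follows.
\begin{enumerate}
\item If $W$ is small, let $z$ be the tail of its pointer. If $e\ne z$, run a forward DFS from $e$ and a backward DFS from $z$ inside $W$. They take turns examining one arc, and stop when one finds a vertex discovered by the other. The connector follows the two stacks from $e$ to $z$, and leaves by the pointer.
\item If $W$ is large and has a cycle separator, let $P$ be a path in $W$ from $e$ to that cycle and then around it. If $W$ is large and has none, let $P$ be the vertex $e$. Call a vertex of $W$ a \emph{door} if it is the tail of an open arc leaving $W$. Let $v$ be the last vertex of $P$ that reaches a door in $W$ without using any other vertex of $P$. The connector follows $P$ to $v$, continues along such a path to a door, and leaves by an open arc.
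\end{enumerate}
The vertex $v$ exists: any path in $W$ from $e$ to a door has a last vertex on $P$. Cells are crossed in topological order, and each open arc leads to a live cell or a target. So this produces a connector.

\begin{proof}[Proof of Lemma~\ref{lem:sweep}]
We bound the cost of the two kinds of crossing, and then show how to maintain the information that they use.

\begin{claim}\label{cl:small}
Crossing a small cell is well defined and takes $O(n^{2/3})$ sequential time. All such crossings together take $\Oh(nd)$ work.
\end{claim}
\begin{proof}
Let $W$ have $a\le n^{2/3}$ internal arcs, and assume $e\ne z$. The searches meet because $W$ is strongly connected. By symmetry, suppose the forward search finds the meeting arc $(u,y)$. The vertex $y$ is still on the backward stack, since otherwise the backward search would already have examined $(u,y)$. So the whole forward stack, followed by the backward stack from $y$ to $z$, is a path.

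Before the meeting arc, the searches examine disjoint sets of arcs whose sizes differ by at most one. So the forward search examines at most $a/2$ of them. Let $A$ be the set of vertices that it has popped. All arcs of $W$ with tails in $A$ have been examined, and they end in $A$ or on the forward stack. Once the connector is pushed, every cell meeting $A$ therefore lies in $A$ and has at most $a/2$ internal arcs.

Charge the crossing to the arcs examined by the forward search. Each of them stops being internal to a cell, or ends up in a cell with at most half as many arcs. So each arc is charged $O(\log N)$ times. Crossings with $e=z$ are charged to $e$.
\end{proof}

The next claim is the reason for bounding the height of $\cC$. It lets us compute separators only once per epoch.

\begin{claim}\label{cl:large}
The sum of $|W|$ over all crossings of large cells $W$ is $\Oh(n)$.
\end{claim}
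\begin{proof}
We count, for each vertex $x$, the crossings of large cells that contain $x$.

Suppose first that a crossed cell $W$ has a cycle separator. After the switch, the vertices of $P$ after $v$ are dead. Indeed, a connector from one of them would leave $W$ at a door, and its last vertex on $P$ up to that point would contradict the choice of $v$. So each live cell that remains in $W$ avoids the cycle and has at most $|W|/2$ vertices. The first crossing of the cell of $x$ in an epoch is of this kind, if the cell is large. Hence $x$ is counted in only $O(\log N)$ epochs.

Fix an epoch, and call the cells at its start \emph{home cells}. Let $Y$ be the home cell of $x$. Each connector starts in at most one home cell. So, over all $x$ and all epochs, connectors that start in the home cell of $x$ contribute at most $\Oh(n^{2/9})\cdot n^{7/9}=\Oh(n)$. It suffices to show that at most $h+1$ connectors of the epoch start outside $Y$ and cross the current cell of $x$. Let them enter that cell at $e_1,\dots,e_k$, in order of time.

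We show that $e_i$ stays on the stack as long as $x$ is unvisited and live. Just before $e_i$ is pushed, it has a path to $x$ consisting of unvisited base vertices. Suppose $e_i$ is popped while $x$ is unvisited and live, and let $w$ be the last visited vertex on this path at that time. Since $w$ was pushed no earlier than $e_i$, it has been popped. But it had a connector by way of $x$ when it was popped, a contradiction.

Thus $e_1,\dots,e_k$ are all on the stack once $e_k$ is pushed. Let $L_i$ be the part of the stack from $e_i$ to $e_{i+1}$. It was pushed during this epoch, before any switch onto a path was completed, so it avoids $\cQ$. It contains the start of the connector through $e_{i+1}$, which is outside $Y$. The set $Y\cup L_i$ is strongly connected, and $Y$ was a cell at the start of the epoch. Therefore $L_i$ meets a cycle of $\cC$.

Let $C_i$ be a cycle met by $L_i$ whose layer $\ell_i$ is least. Then $C_i$ lies in the component of $G-\cQ-\cC_1-\dots-\cC_{\ell_i-1}$ that contains $Y$, so it is determined by $\ell_i$. Each cycle occupies consecutive positions on the stack, and the $e_i$ are base vertices, so the cycles $C_i$ are distinct. Hence the layers $\ell_i$ are distinct, and $k-1\le h$.
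\end{proof}

\begin{claim}\label{cl:maintain}
With high probability, the cells, the open arcs and the pointers can be maintained with $\Oh(n^{2/3})$ depth per switch and $\Oh(nd)$ total work.
\end{claim}
\begin{proof}
\emph{Cells.} A switch splits only the cells that it crosses. We recompute the pieces of a large cell by a call, which Claim~\ref{cl:large} pays for. When a small cell first appears, initially or as a piece of a large cell, we start one instance of (T3) for it and all its later pieces. These instances are disjoint. Each runs for $\Oh(n^{2/3})$ time in total, which also bounds its time in one switch.

Each cell stores its outgoing arcs in search trees. In a split, a largest piece inherits these records. We process only the arcs incident to newly visited vertices or to the other pieces, and say that these arcs \emph{move}. Each arc moves $O(\log N)$ times.

We also keep a topological order, by giving each cell an interval of positions and dividing it among the pieces. For a large cell, the call orders the pieces. For a small cell we order them sequentially, which is paid for because every arc between two pieces moves.

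\emph{Blocks.} Let $\tau=n^{2/3}$. Divide the initial order into $O(n/\tau)$ consecutive \emph{blocks}. A block is either \emph{wide}, consisting of one cell with more than $\tau$ vertices, or \emph{narrow}, consisting of whole cells with at most $2\tau$ vertices in total. When the cell $W$ of a wide block splits, divide its pieces in the same way into $O(|W|/\tau)$ new blocks. Narrow blocks are never divided, so each vertex joins a narrow block at most once. By Claim~\ref{cl:large}, only $\Oh(n^{1/3})$ blocks are ever created.

\emph{Labels.} At the start of the sweep, rank the arcs by a uniformly random permutation. An \emph{exit} of a block is an arc leaving it. The \emph{label} of a cell in a narrow block is the least rank of an open exit whose tail it reaches through unvisited vertices of the block. The label is $\infty$ if there is no such exit, which happens exactly when the cell is dead. The cell keeps its outgoing arcs ordered by value. An open exit has its rank as value, an arc to another cell of the block has that cell's label, and all other arcs have value $\infty$. The label is the least value. After a switch we restore the labels in two steps.

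In the first step, we keep the old status of every exit and account only for vertices deleted inside each existing narrow block. All these blocks are handled in parallel. Flag the pieces of split cells and the cells containing tails of moved arcs. Process the flagged cells of the block one at a time, in reverse topological order. Each reads its least value. If its label has changed, or it is a new non-largest piece, it updates the values of its incoming arcs within the block in one batch and flags the cells of their tails. Each cell is processed at most once, so the depth is $\Oh(\tau)$.

In the second step, we process the blocks one at a time from last to first. When a block's turn comes, the new status of all its exits is known. A wide block is live exactly when it still has an open exit. In a narrow block, call a cell \emph{stale} if its label is the rank of a newly closed exit. We index the cells by label so that these can be listed. In a newly created narrow block, all cells are stale.

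A cell that is not stale keeps its label. Give each vertex of a stale cell the least value among its open exits and its arcs to non-stale cells of the block. One least-label call on the union of the stale cells then gives their new labels. We update the values of their incoming arcs, and close the arcs entering newly dead vertices. This step has depth $\Oh(n^{1/3})\cdot\Oh(\sqrt\tau)=\Oh(n^{2/3})$.

\emph{Work.} Each switch costs $\Oh(1)$ per block. All remaining work is charged to arcs that move or close, or to the arcs incident to a vertex when it joins a narrow block or its label changes. So it suffices to show that the label of each vertex changes $O(\log N)$ times.

The connectors, cells and blocks are all defined without reference to the ranks. Fix all other randomness. For a vertex in a narrow block, the sets of exits defining its label after the successive steps then form a fixed decreasing chain. List these exits in reverse order of their removal from the chain. Each finite label of the vertex is a left-to-right minimum of the ranks in this list. A random permutation has $O(\log N)$ such minima with high probability.

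Finally, a pointer changes only when an arc leaving its cell moves or closes, and the new pointer is read from a search tree.
\end{proof}

We can now run the sweep. Each vertex keeps a count of its open outgoing arcs, and a search tree holds the stack positions with a positive count. So each maximal run of pops takes one parallel step, as does pushing a cycle or part of a path.

To follow pointers quickly, each narrow block keeps a dynamic forest on its small cells. A cell is linked to the cell that its pointer enters, if that cell is small and in the same block. After a switch, we cut the outdated links and then make the new ones. There are $O(\tau)$ changes per block, each charged to an arc that moved or closed, and the blocks work in parallel.

We trace a connector sequentially. On entering a small cell, we find the root of its tree and follow the root's pointer. This leads to a later block, a large cell or a target. On entering a large cell $W$, we cross it with $O(1)$ calls. Once a target is reached, we expand all the jumps in parallel by following pointers, with depth $O(\tau)$. We then cross all the small cells on the connector in parallel.

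Including maintenance, a switch thus has depth $\Oh(n^{2/3})$, plus $\Oh(\sqrt{|W|})$ for each large cell $W$ that it crosses. A large cell has $\sqrt{|W|}\le|W|/n^{1/6}$, so by Claim~\ref{cl:large} the latter terms sum to $\Oh(n^{5/6})$. The separators at the start of an epoch take $\Oh(n^{7/9})$ depth. The total depth is
\[
\Oh\bigl(n^{2/9}\cdot n^{2/3}+n^{5/6}+n^{1/9}\cdot n^{7/9}\bigr)=\Oh(n^{8/9}).
\]
After the first epoch, separators are computed only for pieces of crossed large cells. So Claims~\ref{cl:small}, \ref{cl:large} and~\ref{cl:maintain} bound the total work by $\Oh(nd)$.
\end{proof}

\begin{thebibliography}{CHHR25}\small
\bibitem[AA88]{AA88} A. Aggarwal and R. J. Anderson. A random NC algorithm for depth first search. \emph{Combinatorica}, 8, 1988.
\bibitem[AAK90]{AAK90} A. Aggarwal, R. J. Anderson, and M.-Y. Kao. Parallel depth-first search in general directed graphs. \emph{SIAM J. Comput.}, 19, 1990.
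\bibitem[BCK+24]{BCK24} J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg, and S. Sachdeva. Almost-linear time algorithms for decremental graphs: Min-cost flow from duality. In \emph{FOCS}, 2024.
\bibitem[BGJV25]{BGJV25} J. van den Brand, H. Gholizadeh, Y. Jiang, and T. de Vos. Parallel minimum cost flow in near-linear work and square root depth for dense instances. In \emph{SPAA}, 2025.
\bibitem[CDP25]{CDP25} A. Chauhan, S. Datta, and M. Praveen. Parallel complexity of depth-first-search and maximal path in restricted graph classes. arXiv:2506.14974, 2025.
\bibitem[CF23]{CF23} N. Cao and J. T. Fineman. Parallel exact shortest paths in almost linear work and square root depth. In \emph{SODA}, 2023.
\bibitem[CGG+26]{CGG26} A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, and T. Thierauf. Bipartite matching is in NC. Preprint, 2026.
\bibitem[CHHR25]{CHHR25} D. Q. Chen, D. Hathcock, D E. Hershkowitz, and R. Ravi. The Steiner path aggregation problem. arXiv:2510.01392, 2025.
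\bibitem[Coh97]{Coh97} E. Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. Syst. Sci.}, 55, 1997.
\bibitem[Fin18]{Fin18} J. T. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. In \emph{STOC}, 2018.
\bibitem[GGQ23]{GGQ23} M. Ghaffari, C. Grunau, and J. Qu. Nearly work-efficient parallel DFS in undirected graphs. In \emph{SPAA}, 2023.
\bibitem[GPV93]{GPV93} A. V. Goldberg, S. A. Plotkin, and P. M. Vaidya. Sublinear-time parallel algorithms for matching and related problems. \emph{J. Algorithms}, 14, 1993.
\bibitem[HKM+12]{HKM12} B. Haeupler, T. Kavitha, R. Mathew, S. Sen, and R. E. Tarjan. Incremental cycle detection, topological ordering, and strong component maintenance. \emph{ACM Trans. Algorithms}, 8, 2012.
\bibitem[Ita88]{Ita88} G. F. Italiano. Finding paths and deleting edges in directed acyclic graphs. \emph{Inf. Process. Lett.}, 28, 1988.
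\bibitem[JLS19]{JLS19} A. Jambulapati, Y. P. Liu, and A. Sidford. Parallel reachability in almost linear work and square root depth. In \emph{FOCS}, 2019.
\bibitem[Kao88]{Kao88} M.-Y. Kao. All graphs have cycle separators and planar directed depth-first search is in DNC. In \emph{Aegean Workshop on Computing}, 1988.
\bibitem[KK93]{KK93} M.-Y. Kao and P. N. Klein. Towards overcoming the transitive-closure bottleneck: Efficient parallel algorithms for planar digraphs. \emph{J. Comput. Syst. Sci.}, 47, 1993.
\bibitem[Lub86]{Lub86} M. Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.}, 15, 1986.
\bibitem[PVW83]{PVW83} W. Paul, U. Vishkin, and H. Wagener. Parallel dictionaries on 2--3 trees. In \emph{ICALP}, 1983.
\bibitem[Rei85]{Rei85} J. H. Reif. Depth-first search is inherently sequential. \emph{Inf. Process. Lett.}, 20, 1985.
\bibitem[RHM+23]{RHM23} V. Rozho\v{n}, B. Haeupler, A. Martinsson, C. Grunau, and G. Zuzic. Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. In \emph{STOC}, 2023.
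\bibitem[RZ08]{RZ08} L. Roditty and U. Zwick. Improved dynamic reachability algorithms for directed graphs. \emph{SIAM J. Comput.}, 37, 2008.
\bibitem[Sch08]{Sch08} W. Schudy. Finding strongly connected components in parallel using $O(\log^2 n)$ reachability queries. In \emph{SPAA}, 2008.
\bibitem[ST83]{ST83} D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26, 1983.
\end{thebibliography}

\end{document}
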